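\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\bC}{\mathbf C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\ind}{\mathbf 1}
\newcommand{\n}[1]{\Vert #1\Vert}

\begin{document}

\title[Strichartz estimates for real quadratic forms]
{$L^4$ Strichartz estimates for arbitrary real quadratic forms on the two-torus}
\author{Claude}
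\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega$ be any nondegenerate real binary quadratic form. For the periodic Schr\"odinger flow with symbol $\omega$ and frequencies up to $N$, we prove that the fourth power of the $L^4([0,T]\times\T^2)$ Strichartz constant lies between constant multiples of $1+T+\Lambda$ and $1+T\log N+\Lambda$, for all $T\ge N^{-2}$. Here $\Lambda$ is the explicit contribution of a single lattice line. In particular, the loss on unit time intervals is $O((\log N)^{1/4})$ if and only if $|\omega(k)|\gtrsim\log^{-2}(2+|k|)$ for $k\neq0$. This covers the hyperbolic equation on almost every rectangular torus, where we also obtain small-mass global well-posedness of cubic NLS in $H^s$ for all $s>0$. The logarithmic loss is attained by uncountably many irrational forms. On the other hand, for a residual set of diagonal forms of either signature, the true loss is smaller along a sequence of frequencies.
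\end{abstract}

\maketitle

\section{Introduction}

\subsection{Elliptic and hyperbolic NLS on flat tori}
This paper concerns the dependence of the $L^4$ Strichartz estimate on the Diophantine properties of the dispersion relation. Let $\T^2=(\R/2\pi\Z)^2$ and
\[
\omega(k)=k\cdot\mathsf Mk,
\]
where $\mathsf M$ is a real, symmetric, invertible $2\times2$ matrix. Let $\Omega$ be the Fourier multiplier with symbol $\omega$, and put $S(t)=e^{-it\Omega}$. After a linear change of variables, the cubic nonlinear Schr\"odinger equation on any flat two-torus takes the form
\begin{equation}\label{eq:NLS}
i\partial_t\psi-\Omega\psi=\pm|\psi|^2\psi,\qquad \psi(0)=\psi_0,\qquad x\in\T^2 .
\end{equation}
The equation is elliptic if $\omega$ is definite and hyperbolic otherwise. A rectangular torus of aspect ratio $\rho>0$ corresponds to
\[
\omega^{\pm}_\rho(k)=k_1^2\pm\rho^2k_2^2 .
\]

\subsection{Background and motivation}
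In the elliptic case, the $L^4$ estimate for frequencies up to $N$ holds with a loss of $N^\varepsilon$. This is due to Bourgain \cite{B93} on the square torus and to Bourgain--Demeter \cite{BD15} in general. Herr--Kwak \cite{HK24} found the optimal loss $(\log N)^{1/4}$ on the square torus by means of the Szemer\'edi--Trotter theorem. They also removed the loss on intervals of length $1/\log N$, and deduced small-mass global well-posedness in $H^s$ for $s>0$.

Liang--Shen--Wang \cite{LSW} treated all forms $ak_1^2+bk_2^2$ with $a,b\in\Z\setminus\{0\}$. The optimal loss is $N^{1/4}$ if $-ab$ is a square, as in Wang's theorem \cite{W13} for $k_1^2-k_2^2$, and it is $(\log N)^{1/4}$ otherwise. Xia \cite{X26} added the non-diagonal positive integral forms. For $\omega_\rho^+$ with arbitrary $\rho$, Wang--Xiong \cite{WX26} obtained the loss $(\log N)^{1/2}$ and pointed out that the optimal loss is unknown. The sharp decoupling theorem of Lai--Xu \cite{LX26} for the paraboloid now gives $(\log N)^{1/4}$ for every definite form. Kishimoto \cite{K14} showed that some loss is necessary for almost every $\omega_\rho^+$.

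Less is known for indefinite forms. The results of \cite{LSW} apply to $\omega_\rho^-$ only when $\rho^2\in\Q$, and the decoupling theorem of Guth--Maldague--Oh \cite{GMO} loses a factor $N^\varepsilon$. For a real form, a lattice line can be almost null without being null, so one cannot expect a dichotomy. We show that such lines are the only source of a loss larger than logarithmic, and we compute their effect up to a constant.

\subsection{Main results}

\subsubsection{The Strichartz constant and the line constant}
\begin{definition}
For real $N\ge2$ and $T>0$, let
\begin{align*}
\bC_\omega(N,T)&=\sup_{\phi\ne0}\frac{\n{S(t)P_{\le N}\phi}_{L^4([0,T]\times\T^2)}^4}{\n{\phi}_{L^2(\T^2)}^4},\\
\Lambda_\omega(N,T)&=\max_{k\in\Z^2,\ 0<|k|\le N}\ \min\bigg\{\frac{TN}{|k|},\Big(\frac{T}{|\omega(k)|}\Big)^{1/2}\bigg\},
\end{align*}
with $1/0=\infty$. We abbreviate $\bC_\omega(N)=\bC_\omega(N,1)$.
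\end{definition}
Thus $\bC_\omega$ is the fourth power of the loss.

\subsubsection{Estimates and nonlinear consequences}
\begin{theorem}[$L^4$ estimate for all real forms]\label{thm:main}
For every nondegenerate real form $\omega$, every $N\ge2$ and every $T\ge N^{-2}$,
\begin{equation}\label{eq:main}
1+T+\Lambda_\omega(N,T)\ \lesssim\ \bC_\omega(N,T)\ \lesssim\ 1+T\log N+\Lambda_\omega(N,T).
\end{equation}
The implicit constants depend only on an upper bound for $\n{\mathsf M}+\n{\mathsf M^{-1}}$.
\end{theorem}

\begin{remark}
For $ak_1^2+bk_2^2$ with integer coefficients, $\Lambda_\omega\le T^{1/2}$ if $-ab$ is not a square, and $\Lambda_\omega\sim TN$ for large $N$ if it is. So \eqref{eq:main} contains the fixed-time and short-time estimates of \cite[Theorems 1.3 and 1.4]{LSW}. For definite forms and $T\sim1$, the upper bound also follows from \cite{LX26}. The principal new case is that of indefinite forms with real coefficients.

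The two sides of \eqref{eq:main} agree whenever $T\log N\lesssim1+\Lambda_\omega(N,T)$. In particular, the exact order of $\bC_\omega(N,T)$ is determined for every form when $N^{-2}\le T\le1/\log N$. In this range the estimate is lossless precisely when
\[
T\lesssim\min_{0<|k|\le N}\max\{|k|/N,\ |\omega(k)|\}.
\]
\end{remark}

\begin{corollary}[Diophantine characterization of the loss]\label{cor:dio}
Let $\omega$ be any nondegenerate real form.
\begin{enumerate}
\item $\bC_\omega(N)=O(\log N)$ if and only if $\inf_{k\ne0}|\omega(k)|\log^2(2+|k|)>0$.
\item For $0<\sigma<1$, $\bC_\omega(N)=O(N^\sigma)$ if and only if $\inf_{k\ne0}|\omega(k)|\,|k|^{2\sigma/(1-\sigma)}>0$.
\end{enumerate}
The condition in \textup{(1)} holds for $\omega_\rho^-$ for almost every $\rho>0$.
\end{corollary}

The global theory requires slightly more. Put
\[
\Xi_\omega(N)=\sup_{k\in\Z^2\setminus\{0\}}\frac{\log N}{|\omega(k)|\log^2(N+|k|)} .
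\]

\begin{theorem}[Small-mass global well-posedness]\label{thm:gwp}
Suppose that
\begin{equation}\label{eq:D}
\liminf_{N\to\infty}\Xi_\omega(N)<\infty .
\end{equation}
For every $s>0$ there is $\varepsilon_0=\varepsilon_0(s,\omega)>0$ with the following property. If $\psi_0\in H^s(\T^2)$ and $\n{\psi_0}_{L^2}\le\varepsilon_0$, then \eqref{eq:NLS} has a unique solution in $C(\R;H^s)\cap Y^s_{\rm loc}$. On bounded time intervals the solution depends continuously on the data.

Condition \eqref{eq:D} holds for all definite forms. It holds for $\omega_\rho^-$ for every badly approximable $\rho$, and for almost every $\rho>0$.
\end{theorem}

In the hyperbolic case, this extends \cite[Theorem 1.6]{LSW} from a countable set of aspect ratios to a set of full measure.

\subsubsection{The size of the logarithmic term}
In view of the integral case, it is natural to ask whether the upper bound in \eqref{eq:main} gives the true order of $\bC_\omega(N)$ for every form. It does so for uncountably many irrational forms with bounded $\Lambda_\omega$, but not for all forms.

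\begin{theorem}\label{thm:log}
\leavevmode
\begin{enumerate}
\item Let $\rho=[a_0;a_1,a_2,\dots]$, where $a_i\in\{1,2\}$, and $a_i=2$ unless $i$ is a power of $4$. For $\omega=\omega_\rho^-$ and $N^{-2}\le T\le1$, we have $\bC_\omega(N,T)\sim1+T\log N$.
\item Let $\omega=ak_1^2+bk_2^2$ with $a,b\in\Z\setminus\{0\}$, and let $p$ be a prime whose exponent in $ab$ is odd. Then
\[
\bC_\omega(N,2\pi)\le1+\frac{\log(2N)}{\log p}.
\]
\item There are an absolute constant $C$ and a residual set of $\alpha\in\R\setminus\{0\}$ such that, for $\omega=k_1^2+\alpha k_2^2$,
\[
\bC_\omega(N)\le C\frac{\log N}{\log\log N}\qquad\text{for arbitrarily large }N .
\]
\end{enumerate}
\end{theorem}

Part (3) shows that $(\log N)^{1/4}$ is not the true order of the loss on every torus, even for the elliptic equation. Hence neither side of \eqref{eq:main} is exact in general. We do not determine the exact order when $1+\Lambda_\omega\ll T\log N$. In particular, the order of $\bC_\omega(N)$ for a Lebesgue-typical form remains open.

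\subsubsection{Comparison with earlier methods}
Our proof uses neither incidence geometry nor decoupling. As in \cite{HK24,LSW,WX26}, we count weighted parallelograms with almost orthogonal sides. Two ideas in the argument have close precedents for definite forms. Wang--Xiong \cite{WX26} use positivity of the Fej\'er kernel and a mass-weighted Cauchy--Schwarz inequality to localize without losing a constant. Lai--Xu \cite{LX26} form a sum of squares with one side of the parallelogram fixed, and obtain cancellation by exchanging the two sides. Their cancellation depends on Euclidean orthogonality.

For an indefinite form, no single Euclidean structure makes the sides of all resonant parallelograms perpendicular. We therefore attach a different Gaussian to each direction, and compare the directions through a potential defined on a cone of metrics (Lemma~\ref{lem:potential}). The use of Gaussians is in the spirit of heat-flow monotonicity \cite{BBCH}. Directions near the null cone are handled by the two-parameter Whitney decomposition of Lee \cite{L06} and Vargas \cite{V05}. The proof of Theorem~\ref{thm:log}(2) decomposes into residue classes, as was done for the parabola in \cite{GLY,DFGGL}. The nonlinear argument is that of Herr--Kwak \cite{HK24}.

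\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and reduces the linear problem to counting. Section~\ref{sec:str} proves Theorem~\ref{thm:main}, Corollary~\ref{cor:dio} and Theorem~\ref{thm:log}. Section~\ref{sec:gwp} proves Theorem~\ref{thm:gwp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Fourier and frequency notation}
We write $\phi(x)=\sum_k\widehat\phi(k)e^{ik\cdot x}$. For $E\subset\Z^2$, $P_E$ is the projection to frequencies in $E$. We put $A_N=[-N,N]^2\cap\Z^2$ and $P_{\le N}=P_{A_N}$. By Galilean invariance and unitarity, $\bC_\omega(N,T)$ does not change if $A_N$ is translated by a lattice vector or $[0,T]$ by a real number. Quadratic forms are identified with symmetric matrices, and $\n\cdot$ is then the operator norm. The closed disc of center $z$ and radius $r$ is $D(z,r)$.

\subsection{$U$-$V$ spaces}
Let $V^2$ be the space of right-continuous functions of bounded $2$-variation that vanish at $-\infty$. Set
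\[
\n\psi_{Y^s}^2=\sum_{k\in\Z^2}(1+|k|^2)^s\,\n{e^{it\omega(k)}\widehat\psi(t,k)}_{V^2_t}^2,
\]
and let $Y^s(I)$ be the restriction space on an interval $I$. We use the following facts from \cite[Section 2]{HTT} and \cite[Section 4]{HK24}. Their proofs do not depend on the symbol.
\begin{itemize}
\item[(Y1)] Squared $Y^s(I)$ norms add over disjoint frequency sets. Also $\n{S(t)\phi}_{Y^0(I)}\lesssim\n\phi_{L^2}$ and $\n\psi_{L^\infty(I;L^2)}\lesssim\n\psi_{Y^0(I)}$.
\item[(Y2)] For $t_0\in I$ and $G\in L^1(I;L^2)$,
\[
\Big\Vert\int_{t_0}^tS(t-t')G(t')\,dt'\Big\Vert_{Y^0(I)}\lesssim\sup_{\n\chi_{Y^0(I)}\le1}\Big|\int_{I\times\T^2}G\overline\chi\Big| .
\]
\item[(Y3)] If $\n{S(t)P_E\phi}_{L^4(I\times\T^2)}\le A\n\phi_{L^2}$ for all $\phi$, then $\n{P_E\psi}_{L^4(I\times\T^2)}\lesssim A\n{P_E\psi}_{Y^0(I)}$.
\end{itemize}

\subsection{Resonance notation}
Let $B(u,v)=u\cdot\mathsf Mv$. A parallelogram $Q=(\xi,u,v)$ has sides $u,v$, which may vanish, and vertices
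\[
\xi_1=\xi,\qquad\xi_2=\xi+u,\qquad\xi_3=\xi+u+v,\qquad\xi_4=\xi+v .
\]
For finitely supported $f:\R^2\to[0,\infty)$ and $\delta>0$, put
\[
f(Q)=\prod_{i=1}^4f(\xi_i),\qquad K(u,v)=\Big(1-\frac{|B(u,v)|}\delta\Big)_+,\qquad\cN_\delta(f)=\sum_QK(u,v)f(Q).
\]
Sums over $Q$ are always restricted to $f(Q)>0$. Fej\'er's formula reads
\begin{equation}\label{eq:fejer}
K(u,v)=\frac\delta\pi\int_\R\Big(\frac{\sin\delta t}{\delta t}\Big)^2e^{-2itB(u,v)}\,dt .
\end{equation}
It shows that, for fixed $v$, the kernel $(x,y)\mapsto K(y-x,v)$ is positive semidefinite.

\begin{lemma}[Reduction to counting; cf.\ \cite{HK24,WX26}]\label{lem:red}
Let $\delta=1/T$. Then, with absolute constants,
\[
\bC_\omega(N,T)\sim T\sup\big\{\cN_\delta(f):\ f\ge0,\ \operatorname{supp}f\subset A_N,\ \n f_{\ell^2}=1\big\}.
\]
\end{lemma}
\begin{proof}
Let $\phi=P_{\le N}\phi$. Since $\omega(\xi_1)-\omega(\xi_2)+\omega(\xi_3)-\omega(\xi_4)=2B(u,v)$, formula \eqref{eq:fejer} gives
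\[
\int_\R\Big(\frac{\sin\delta t}{\delta t}\Big)^2\n{S(t)\phi}_{L^4_x}^4\,dt
=4\pi^3T\sum_{\xi,u,v}K(u,v)\,\widehat\phi(\xi_1)\overline{\widehat\phi(\xi_2)}\widehat\phi(\xi_3)\overline{\widehat\phi(\xi_4)} .
\]
The left side dominates a constant multiple of the integral over $[0,T]$. Splitting $\R$ into intervals of length $T$ shows that it is $O(\bC_\omega(N,T)\n\phi_{L^2}^4)$. The right side can only increase if $\widehat\phi$ is replaced by $|\widehat\phi|$.
\end{proof}

Two elementary facts will be used repeatedly. First, let $R_f(w)=\sum_\xi f(\xi)^2f(\xi+w)^2$. Then $\sum_wR_f(w)=\n f_{\ell^2}^4$, and the arithmetic--geometric mean inequality gives
\begin{equation}\label{eq:R}
\sum_\xi f(Q)\le\min\Big\{R_f(u),\ R_f(v),\ \tfrac12\big(R_f(u+v)+R_f(u-v)\big)\Big\}.
\end{equation}
Second, let $\Gamma\subset\R^2$ be a lattice of covolume $\Delta$, and let $\mathcal B$ be a compact convex set symmetric about $0$. Pick's formula for the convex hull of $\mathcal B\cap\Gamma$ shows that
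\begin{equation}\label{eq:pick}
\text{either }\ \#(\mathcal B\cap\Gamma)\lesssim|\mathcal B|/\Delta\quad\text{or }\ \mathcal B\cap\Gamma\text{ lies on a line through }0 .
\end{equation}

\section{Strichartz estimates}\label{sec:str}

\subsection{Counting input for the Strichartz estimates}\label{sub:count}
In this subsection all implicit constants are absolute, and $B$ is one of the two model forms
\begin{equation}\label{eq:models}
B(x,y)=x_1y_1+x_2y_2\qquad\text{or}\qquad B(x,y)=x_1y_2+x_2y_1 .
\end{equation}
In both cases $B(x,y)=x\cdot\mathsf Jy$ with $\mathsf J$ symmetric and orthogonal. We fix a finitely supported $f\ge0$ with $\n f_{\ell^2}=1$, and we regard $F=f^2$ as a probability measure on $\R^2$.

\subsubsection{The Gaussian mechanism}
For a positive definite quadratic form $g$, define
\[
\gamma_g(x)=\frac{\sqrt{\det g}}{2\pi}e^{-g(x)/2},\qquad
k_g(x,y)=\int_{\R^2}\frac{\gamma_g(x-c)\gamma_g(y-c)}{(F*\gamma_g)(c)}\,dc,\qquad\Psi_g(z)=k_g(z,z).
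\]
The parallelogram law gives
\begin{equation}\label{eq:kPsi}
k_g(x,y)=e^{-g(x-y)/4}\,\Psi_g\Big(\frac{x+y}2\Big).
\end{equation}
The second part of the next lemma is the data processing inequality for the $\chi^2$-divergence.

\begin{lemma}\label{lem:gauss}
\leavevmode
\begin{enumerate}
\item Let $\nu$ be a probability measure on $\operatorname{supp}F$, with mean $\bar\nu$ and relative entropy $\operatorname{Ent}(\nu)=\int\log(d\nu/dF)\,d\nu$. Then
\[
0\le\log\Psi_g(z)\le\operatorname{Ent}(\nu)+\frac12g(z-\bar\nu)+\frac12\int g(z-\eta)\,d\nu(\eta).
\]
\item If $g\le g'$, then $k_{g'}-k_g$ is a positive semidefinite kernel. In particular $\Psi_g\le\Psi_{g'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Both $\gamma_g$ and $F*\gamma_g$ have integral one, so $\Psi_g\ge1$ by Cauchy--Schwarz. Put
\[
V=\int g(\eta-\bar\nu)\,d\nu(\eta)=\int g(z-\eta)\,d\nu(\eta)-g(z-\bar\nu).
\]
By Jensen's inequality,
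\[
(F*\gamma_g)(c)\ge\exp\Big(-\operatorname{Ent}(\nu)+\int\log\gamma_g(\eta-c)\,d\nu(\eta)\Big)=e^{-\operatorname{Ent}(\nu)-V/2}\gamma_g(\bar\nu-c).
\]
The upper bound follows because $\int\gamma_g(z-c)^2\gamma_g(\bar\nu-c)^{-1}\,dc=e^{g(z-\bar\nu)}$.

(2) We have $\gamma_g=\gamma_{g'}*\beta$, where $\beta$ is the centered, possibly degenerate, Gaussian probability measure with covariance $g^{-1}-(g')^{-1}\ge0$. For a finitely supported real measure $\sigma$, Cauchy--Schwarz gives the pointwise bound
\[
\frac{(\sigma*\gamma_g)^2}{F*\gamma_g}\le\frac{(\sigma*\gamma_{g'})^2}{F*\gamma_{g'}}*\beta .
\]
Integrating, we obtain $\iint k_g\,d\sigma\,d\sigma\le\iint k_{g'}\,d\sigma\,d\sigma$.
\end{proof}

Let $Q$ be a parallelogram with $f(Q)>0$ and $(u,v)\ne(0,0)$, and let $z$ be its center. Define
\begin{gather*}
d(Q)=\max\{|u|,|v|\},\qquad\cL(Q)=\prod_{i=1}^4F\big(D(\xi_i,d(Q)/200)\big)^{-1/4}\ge1,\\
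\Phi_g(Q)=e^{-(g(u)+g(v))/4}\,\Psi_g(z),\qquad U_Q(g)=\int_0^\infty\big(\Phi_{tg}(Q)-\ind_{t<1}\big)\frac{dt}t .
\end{gather*}
These quantities are unchanged when $u$ and $v$ are exchanged. Let $\cG$ be the convex set of forms $g$ with $\frac1{16}|x|^2\le g(x)\le4|x|^2$.

\begin{lemma}[The potential of a parallelogram]\label{lem:potential}
For $g,g'\in\cG$ and $c>0$, the integral $U_Q(cg)$ converges absolutely, and
\begin{equation}\label{eq:U}
U_Q(cg)=U_Q(g)-\log c,\qquad|U_Q(g)-U_Q(g')|\lesssim\cL(Q)\,\n{g-g'} .
\end{equation}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:gauss}(1) with $\nu=F$ gives $\Phi_{tg}(Q)=1+O(t)$ as $t\to0$. To treat large $t$, define $\ell>0$ by
\[
\ell^2=\frac{g(u)+g(v)}4=\frac14\sum_{i=1}^4g(\xi_i-z),
\]
so that $\ell\ge d(Q)/8$. Let $\nu_i$ be $F$ conditioned on $D(\xi_i,d(Q)/200)$, and put $\nu=\frac14\sum_i\nu_i$. By convexity, $\operatorname{Ent}(\nu)\le\log\cL(Q)$. In the norm $\sqrt g$, each of the four discs has radius at most $d(Q)/100\le\ell/10$. Hence
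\[
g(z-\bar\nu)\le(\ell/10)^2,\qquad\int g(z-\eta)\,d\nu(\eta)\le(11\ell/10)^2 .
\]
Lemma~\ref{lem:gauss}(1) now yields
\begin{equation}\label{eq:tail}
\Psi_{tg}(z)\le\cL(Q)\,e^{2t\ell^2/3}\qquad(t>0).
\end{equation}
Since $\Phi_{tg}(Q)=e^{-t\ell^2}\Psi_{tg}(z)$, the integral converges. The first formula in \eqref{eq:U} is a change of variables in $t$.

For the second, convexity of $\cG$ allows us to assume that $\eta:=16\n{g-g'}\le1/20$. Then $g''=e^{-\eta}g'$ satisfies $e^{-2\eta}g\le g''\le g$. By Lemma~\ref{lem:gauss}(2),
\[
\Phi_{tg''}(Q)\le\exp(-te^{-2\eta}\ell^2)\,\Psi_{tg}(z).
\]
We have $U_Q(g')=U_Q(g'')-\eta$. Therefore \eqref{eq:tail} and Frullani's integral give
\begin{align*}
U_Q(g')-U_Q(g)&\le\cL(Q)\int_0^\infty\big(e^{-te^{-2\eta}\ell^2}-e^{-t\ell^2}\big)e^{2t\ell^2/3}\,\frac{dt}t\\
&=\cL(Q)\log\frac1{3e^{-2\eta}-2}\lesssim\eta\,\cL(Q).
\end{align*}
Exchanging $g$ and $g'$ completes the proof.
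\end{proof}

We next choose metrics adapted to a direction. For $u,v\ne0$, put
\[
\pi_v(x)=\frac{\det(x,v)^2}{|v|^2},\qquad\pi_v^*(x)=\frac{B(x,v)^2}{|v|^2},\qquad\theta(u,v)=\frac{|B(u,v)|}{|u||v|},\qquad\kappa(v)=\theta(v,v).
\]
If one of $u,v$ vanishes, we set $\theta(u,v)=1$. The matrices of $\pi_v$ and $\pi_v^*$ are the orthogonal projections onto $v^\perp$ and $\R\mathsf Jv$. For projections onto two lines at angle $\vartheta$, the difference has norm $|\sin\vartheta|$ and the sum has eigenvalues $1\pm\cos\vartheta$. Thus, for $u,v\neq0$,
\begin{equation}\label{eq:proj}
\n{\pi_u-\pi_v^*}=\n{\pi_v-\pi_u^*}=\theta(u,v),\qquad\pi_v(x)+\pi_v^*(x)\ge\tfrac12\kappa(v)^2|x|^2 .
\end{equation}
Since $\kappa(v)=\n{\pi_v-\pi_v^*}$, the triangle inequality gives $|\kappa(u)-\kappa(v)|\le2\theta(u,v)$.

The next proposition is the main step. On its right side, a parallelogram with nonzero sides is charged only in proportion to the failure of their orthogonality.

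\begin{proposition}\label{prop:key}
For every $\delta>0$,
\[
\sum_{\substack{Q:\ u,v\ne0\\ \kappa(u)\ge3/4}}K(u,v)f(Q)\lesssim\sum_{Q:\ (u,v)\ne(0,0)}\theta(u,v)\,\cL(Q)\,K(u,v)f(Q).
\]
\end{proposition}
\begin{proof}
Let $W(v)=\min\{1,4(\kappa(v)-\frac12)_+\}$. Then $W(v)=1$ if $\kappa(v)\ge3/4$, and
\begin{equation}\label{eq:W}
|W(u)-W(v)|\le8\theta(u,v).
\end{equation}
Suppose that $W(v)>0$. By \eqref{eq:proj}, the forms $g_1=2\pi_v+\pi_v^*$, $g_0=\frac12\pi_v+\pi_v^*$ and $2g_0$ belong to $\cG$. Define
\begin{equation}\label{eq:A}
\cA_v(Q)=U_Q(g_1)-U_Q(g_0)=U_Q(2\pi_v+\pi_v^*)-U_Q(\pi_v+2\pi_v^*)-\log2 .
\end{equation}
If $W(v)=0$, put $\cA_v(Q)=0$. In both cases $|\cA_v(Q)|\lesssim\cL(Q)$ by Lemma~\ref{lem:potential}.

\smallskip\noindent\emph{Positivity.}
Fix $v\neq0$ with $W(v)>0$. Parametrize $Q$ by the midpoints $x=\xi+v/2$ and $y=x+u$ of its two $v$-sides. Then $f(Q)=h(x)h(y)$, where $h(x)=f(x-v/2)f(x+v/2)$. Since $\pi_v(v)=0$, we have $g_0(v)=g_1(v)$. So \eqref{eq:kPsi} gives
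\[
\cA_v(Q)=\int_0^\infty e^{-tg_0(v)/4}\,(k_{tg_1}-k_{tg_0})(x,y)\,\frac{dt}t .
\]
As $g_0\le g_1$, this is a positive semidefinite kernel on $\operatorname{supp}h$, by Lemma~\ref{lem:gauss}(2). By the Schur product theorem, so is its product with $K(y-x,v)$. Summing over $v$, we conclude that
\begin{equation}\label{eq:pos}
\sum_{Q:\ v\ne0}W(v)\cA_v(Q)\,K(u,v)f(Q)\ge0 .
\end{equation}

\smallskip\noindent\emph{Cancellation.}
Let $u,v\ne0$. We claim that
\begin{equation}\label{eq:cancel}
W(v)\cA_v(Q)+W(u)\cA_u(Q)=-2(\log2)W(u)+O\big(\theta(u,v)\cL(Q)\big).
\end{equation}
If one of $W(u),W(v)$ vanishes, this is immediate from \eqref{eq:W}. Otherwise, \eqref{eq:A} gives
\begin{align*}
\cA_v(Q)+\cA_u(Q)+2\log2={}&\big[U_Q(2\pi_v+\pi_v^*)-U_Q(2\pi_u^*+\pi_u)\big]\\
&+\big[U_Q(2\pi_u+\pi_u^*)-U_Q(2\pi_v^*+\pi_v)\big].
\end{align*}
By \eqref{eq:proj} and \eqref{eq:U}, each bracket is $O(\theta(u,v)\cL(Q))$. Together with \eqref{eq:W}, this proves \eqref{eq:cancel}.

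Now symmetrize the terms of \eqref{eq:pos} with $u\ne0$ under the exchange of $u$ and $v$, and apply \eqref{eq:cancel}. In the terms with $u=0$, use $|\cA_v(Q)|\lesssim\cL(Q)$ and $\theta(0,v)=1$. This gives
\[
(\log2)\sum_{Q:\ u,v\ne0}W(u)K(u,v)f(Q)\lesssim\sum_{Q:\ (u,v)\ne(0,0)}\theta(u,v)\cL(Q)K(u,v)f(Q),
\]
which proves the proposition.
\end{proof}

\subsubsection{Counting in a lattice}
We shall need the following bound for lattices that may have very short vectors.

\begin{proposition}\label{prop:lattice}
Let $\Gamma\subset\R^2$ be a lattice of covolume $\Delta$ whose shortest nonzero vector has length $\lambda$. If $f\ge0$ is supported in a subset of $\Gamma$ of diameter at most $L$, then
\[
\sum_{\substack{Q:\ u,v\ne0\\ \kappa(u)\ge3/4}}K(u,v)f(Q)\lesssim\Big(\log\Big(2+\frac L\lambda\Big)+\frac\delta\Delta+\frac{\min\{L,\sqrt\delta\}}\lambda\Big)\n f_{\ell^2}^4 .
\]
\end{proposition}
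\begin{proof}
Normalize $\n f_{\ell^2}=1$. We estimate the right side of Proposition~\ref{prop:key}. By symmetry we may assume $|v|\le|u|$. Consider the terms with $r/2<|u|\le r$, where $r\in2^\Z$ and necessarily $\lambda\le r\le2L$. For these terms
\[
\cL(Q)f(Q)\le f_r(Q),\qquad\text{where}\quad f_r(\xi)=f(\xi)\,F\big(D(\xi,r/400)\big)^{-1/4}
\]
on $\operatorname{supp}f$, and $f_r=0$ elsewhere. Tile the plane by squares $q$ of side $r/600$. Then $\sum_{\xi\in q}f_r(\xi)^2\le F(q)^{1/2}$, and so
\[
\sum_{|u|\le r}R_{f_r}(u)\le\sum_{\operatorname{dist}(q,q')\le r}F(q)^{1/2}F(q')^{1/2}\lesssim1 .
\]
By \eqref{eq:R}, the contribution of the scale $r$ is therefore at most a constant times
\[
e(r)=\sup_{r/2<|u|\le r}\ \sum_{\substack{v\in\Gamma,\ |v|\le r\\|B(u,v)|\le\delta}}\theta(u,v).
\]

Put $h=\min\{r,2\delta/r\}$. Each $v$ in this sum is within distance $h$ of the line $(\mathsf Ju)^\perp$, and $\theta(u,v)\le\min\{1,h/|v|\}$. By \eqref{eq:pick}, the number of such $v$ with $0<|v|\le t$ is $O(th/\Delta+t/\lambda)$. Summing over $t=h,2h,4h,\dots$ up to $2r$, and adding the term $v=0$, we find
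\[
e(r)\lesssim1+\Big(\frac{h^2}\Delta+\frac h\lambda\Big)\log\frac{2r}h .
\]
There are $O(\log(2+L/\lambda))$ scales $r$. If $r\le\sqrt{2\delta}$, then $h=r$, and the second term sums geometrically to $O(\delta/\Delta+\min\{L,\sqrt\delta\}/\lambda)$. Larger scales occur only if $L\gtrsim\sqrt\delta$. For them $h=2\delta/r$, and the second term sums to $O(\delta/\Delta+\sqrt\delta/\lambda)$.
\end{proof}

\subsection{The Strichartz estimates}
We prove the upper bound in Theorem~\ref{thm:main}. Put $\delta=1/T$ and
\[
H=\delta\,\Lambda_\omega(N,T)=\max_{0<|k|\le N}\min\Big\{\frac N{|k|},\Big(\frac\delta{|\omega(k)|}\Big)^{1/2}\Big\},\qquad E=\log N+\delta+H .
\]
By Lemma~\ref{lem:red}, it suffices to show that $\cN_\delta(f)\lesssim E$ for $f\ge0$ supported in $A_N$ with $\n f_{\ell^2}=1$.

A linear change of variables, bounded and with bounded inverse, turns $\pm B$ into one of the forms \eqref{eq:models}. We may thus assume that $B$ is a model form and that $f$ is supported in $\Gamma\cap D(0,CN)$. Here $\Gamma$ is the image of $\Z^2$. Its covolume and its shortest length are comparable to $1$. Parallelograms with a zero side contribute at most $2$ by \eqref{eq:R}, so we assume $u,v\ne0$.

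\subsubsection{The definite case}
Here $\kappa\equiv1$. Proposition~\ref{prop:lattice} gives $\cN_\delta(f)\lesssim\log N+\delta+\sqrt\delta\lesssim E$.

\subsubsection{The indefinite case}
Now $B(u,v)=u_1v_2+u_2v_1$. By the definition of $H$,
\begin{equation}\label{eq:H}
\min\Big\{\frac N{|w|},\Big(\frac\delta{|w_1w_2|}\Big)^{1/2}\Big\}\lesssim1+H\qquad\text{for all }w\in\Gamma\setminus\{0\}.
\end{equation}
Let $|B(u,v)|\le\delta$, and put
\[
X=\max\{|u_1|,|v_1|\},\qquad Y=\max\{|u_2|,|v_2|\}.
\]
Both are $O(N)$. Call a vector $w$ \emph{dominant} if $|w_1|\ge X/2$ and $|w_2|\ge Y/2$. Suppose that neither side is dominant. After exchanging the sides if necessary, we have
\[
|u_1|=X,\qquad|u_2|<Y/2,\qquad|v_1|<X/2,\qquad|v_2|=Y .
\]
In this situation both diagonals $u\pm v$ are dominant, and $\frac34XY\le|B(u,v)|\le\delta$.

\smallskip\noindent\emph{Case 1: $XY\le2\delta$.}
Either a side is dominant or both diagonals are. Let $w\in\{u,v,u+v,u-v\}$ be dominant. Then $|w|\lesssim N$, $|w_1w_2|\le8\delta$, and $u,v$ lie in the box
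\[
\mathcal B_w=[-2|w_1|,2|w_1|]\times[-2|w_2|,2|w_2|].
\]
We claim that $\#(\mathcal B_w\cap\Gamma)\lesssim1+\delta+H$. By \eqref{eq:pick}, we may assume that $\mathcal B_w\cap\Gamma=\{jw':|j|\le J\}$ with $w'\in\Gamma\setminus\{0\}$. Then $J|w'|\lesssim N$ and $J^2|w_1'w_2'|\lesssim\delta$, so $J\lesssim1+H$ by \eqref{eq:H}. This proves the claim.

Consequently each $w$ occurs as a dominant side or diagonal of only $O(E)$ pairs $(u,v)$. By \eqref{eq:R}, Case 1 contributes $O(E)\sum_wR_f(w)=O(E)$.

\smallskip\noindent\emph{Case 2: $XY>2\delta$.}
One side is dominant, and by symmetry we assume it is $u$. Fix $a,b\in2^\Z$ and consider the parallelograms with
\begin{equation}\label{eq:ab}
a\le|u_1|<2a,\qquad b\le|u_2|<2b .
\end{equation}
For them $|v_1|<4a$, $|v_2|<4b$, and $a,b\lesssim N$. Put $L=\sqrt{ab}$ and
\[
\mathsf D=\operatorname{diag}(L/a,\,L/b).
\]
The map $\mathsf D$ preserves $B$ and area. Both coordinates of $\mathsf Du$ have absolute value in $[L,2L)$, so $\kappa(\mathsf Du)\ge4/5$. Let $\mathsf Dw$ be a shortest nonzero vector of $\mathsf D\Gamma$, and let $\lambda$ be its length. Then $1\lesssim|w|\lesssim\lambda N/L$ and $|w_1w_2|\le\lambda^2$. By \eqref{eq:H},
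\begin{equation}\label{eq:boost}
L/\lambda\lesssim N,\qquad\min\{L,\sqrt\delta\}/\lambda\lesssim1+H .
\end{equation}

Tile the plane by rectangles of size $\frac a4\times\frac b4$. Call a quadruple of tiles $(q_1,\dots,q_4)$ admissible if one of the parallelograms under consideration has $\xi_i\in q_i$ for all $i$. For an admissible quadruple, set
\[
\tilde f=\sum_{i=1}^4F(q_i)^{-1/2}f\ind_{q_i},\qquad F=f^2 .
\]
Then $\n{\tilde f}_{\ell^2}\le4$, and $\mathsf D(\operatorname{supp}\tilde f)$ has diameter $O(L)$. If $\xi_i\in q_i$ for all $i$, then $f(Q)\le\tilde f(Q)\prod_iF(q_i)^{1/2}$. Apply Proposition~\ref{prop:lattice} to $\tilde f\circ\mathsf D^{-1}$ and use \eqref{eq:boost}. The contribution of the quadruple is then at most a constant times
\[
E\prod_{i=1}^4F(q_i)^{1/2}\le E\,\big(F(q_1)F(q_2)+F(q_4)F(q_3)\big).
\]

It remains to sum over $a$, $b$ and the admissible quadruples. If $(x,y)$ belongs to $q_1\times q_2$ or to $q_4\times q_3$, then \eqref{eq:ab} gives
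\[
a/2\le|x_1-y_1|\le3a,\qquad b/2\le|x_2-y_2|\le3b .
\]
So a given pair $(x,y)$ arises from $O(1)$ choices of $(a,b)$, and from $O(1)$ admissible quadruples for each choice. Hence Case 2 contributes $O(E)\sum_{x,y}F(x)F(y)=O(E)$. This proves the upper bound in \eqref{eq:main}. \qed

\subsection{Sharpness of the estimates}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
We use Lemma~\ref{lem:red} with $\delta=1/T\le N^2$. Let $0<|k|\le N$, and let $J$ be the integer part of $\min\{N/|k|,(\delta/|\omega(k)|)^{1/2}\}$. Let $f$ be the indicator function of $\{jk:0\le j\le J\}$. Its support contains $\gtrsim(J+1)^3$ parallelograms. Each of them satisfies $|B(u,v)|\le J^2|\omega(k)|/4\le\delta/4$. Hence $\cN_\delta(f)\gtrsim(J+1)\n f_{\ell^2}^4$, which gives $\bC_\omega\gtrsim T+\Lambda_\omega$.

Next let $f$ be the indicator function of $A_{c\sqrt\delta}$, with $c>0$ small. Every parallelogram in its support has $K\ge1/2$. Thus $\cN_\delta(f)\gtrsim(\#A_{c\sqrt\delta})\n f_{\ell^2}^4\gtrsim\delta\n f_{\ell^2}^4$, and $\bC_\omega\gtrsim1$.
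\end{proof}

\begin{lemma}[Typical aspect ratios]\label{lem:ae}
Condition \eqref{eq:D} holds for $\omega=\omega_\rho^-$ for almost every $\rho>0$.
\end{lemma}
\begin{proof}
Let $\rho$ range over a compact interval $I\subset(0,\infty)$, and let $A\ge1$, $N\ge3$. Suppose that $\Xi_\omega(N)>A$. Then some $k\ne0$ satisfies $|\omega(k)|<A^{-1}\log N/\log^2(N+|k|)\le1$. This forces $q=|k_2|\ge1$. Since $|\omega(k)|\ge\rho q\operatorname{dist}(q\rho,\Z)$, the set of such $\rho\in I$ has measure at most
\[
\frac{C_I}A\sum_{q\ge1}\frac{\log N}{q\log^2(N+q)}\lesssim_I\frac1A ,
\]
uniformly in $N$. By Fatou's lemma along integer $N$, the set where \eqref{eq:D} fails has measure $O_I(1/A)$ for every $A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dio}]
By Theorem~\ref{thm:main}, we may replace $\bC_\omega(N)$ by $\Lambda_\omega(N,1)$ in both statements. If $\omega$ vanishes at a nonzero lattice point, then $\Lambda_\omega(N,1)\gtrsim N$ for large $N$, and all the conditions fail. Assume that this does not happen.

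In (1), sufficiency follows from $\Lambda_\omega(N,1)\le\max_{0<|k|\le N}|\omega(k)|^{-1/2}$. For necessity take $N=|k|^2$. This gives $\min\{|k|,|\omega(k)|^{-1/2}\}\lesssim\log|k|$, which implies the condition for all large $|k|$, and hence for all $k\neq0$.

In (2), sufficiency follows from
\[
\min\{N/|k|,|\omega(k)|^{-1/2}\}\le(N/|k|)^\sigma|\omega(k)|^{-(1-\sigma)/2}.
\]
For necessity we may assume $|\omega(k)|\le1/4$. Taking $N=|k|\,|\omega(k)|^{-1/2}$ gives $|\omega(k)|^{-(1-\sigma)/2}\lesssim|k|^\sigma$.

Finally, finiteness of $\Xi_\omega(N)$ for a single $N$ implies the condition in (1). So the last assertion follows from Lemma~\ref{lem:ae}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}\textup{(1)}]
The number $\rho$ is badly approximable, so $|\omega(k)|\gtrsim1$ for $k\ne0$. The upper bound follows from \eqref{eq:main}. Since $\bC_\omega(N)\le\lceil1/T\rceil\bC_\omega(N,T)$, the lower bound reduces to $\bC_\omega(N)\gtrsim\log N$.

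Let $p_j/q_j$ be the convergents of $\rho$, and put $e_j=(p_j,q_j)$. The standard identities for continued fractions give
\[
\omega(xe_j+ye_{j-1})=\omega(e_j)\,(x-\rho_{j+1}y)(x+\sigma_jy),\qquad|\omega(e_j)|\lesssim1,
\]
where
\[
\rho_{j+1}=[a_{j+1};a_{j+2},\dots],\qquad\sigma_j=\frac{p_{j-1}+\rho q_{j-1}}{p_j+\rho q_j}=\frac1{a_j+\sigma_{j-1}} .
\]
Let $m$ be a large power of $4$, and take $j=2m$. Then $a_i=2$ for $|i-j|<m$. The map $t\mapsto1/(2+t)$ contracts $[0,\infty)$ by a factor $4$. Therefore $\rho_{j+1}=\sqrt2+1+O(4^{-m})$ and $\sigma_j=\sqrt2-1+O(4^{-m})$. In the lattice coordinates $n=(x-y,y)$, the coefficients of $\omega$ thus differ by $O(4^{-m})$ from those of $\omega(e_j)(n_1^2-2n_2^2)$.

Let $f$ be the indicator function of $\{n\in A_R\}$, where $R=c2^m$ and $c$ is a small dyadic constant. By \cite[Lemma 3.11]{LSW}, $A_R$ contains $\gtrsim R^4\log R$ parallelograms whose sides are exactly orthogonal for $n_1^2-2n_2^2$. Each of them has $|B(u,v)|\le1/2$. So $\cN_1(f)\gtrsim m\n f_{\ell^2}^4$. Since $|e_j|\lesssim3^j$, the function $f$ is supported in $A_{C18^m}$ in the original coordinates. Lemma~\ref{lem:red} and monotonicity in $N$ complete the proof.
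\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}\textup{(2)}]
Let $\cN_0(f)=\sum_{B(u,v)=0}f(Q)$. By orthogonality, $2\pi\bC_\omega(N,2\pi)$ is the supremum of $\cN_0(f)$ over $f\ge0$ supported in $A_N$ with $\n f_{\ell^2}=1$. It suffices to prove that
\begin{equation}\label{eq:exact}
\cN_0(f)\le4\Big(1+\frac{\log(2N)}{\log p}\Big)\n f_{\ell^2}^4 .
\end{equation}
After dividing $a$ and $b$ by a power of $p$ and exchanging the coordinates, we may assume $p\nmid a$. Let $\operatorname{ord}$ be the $p$-adic valuation. Since $\operatorname{ord}b$ is odd,
\[
o(w):=\operatorname{ord}\omega(w)=\min\{2\operatorname{ord}w_1,\ \operatorname{ord}b+2\operatorname{ord}w_2\}.
\]
Thus $\omega(w)\ne0$ for $w\ne0$, and the sets $\Gamma_j=\{w\in\Z^2:o(w)\ge j\}$ are nested subgroups with $\Gamma_0=\Z^2$. We also have the identity
\begin{equation}\label{eq:gram}
\omega(u)\omega(v)=B(u,v)^2+ab\det(u,v)^2 .
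\end{equation}
It shows that $o(u)$ and $o(v)$ have opposite parity whenever $u,v\ne0$ and $B(u,v)=0$. Let $Z(f)$ be the sum of $f(Q)$ over such parallelograms for which $o(v)$ has a prescribed parity. By symmetry, $Z(f)$ does not depend on the parity chosen. Moreover $\cN_0(f)\le2Z(f)+2\n f_{\ell^2}^4$.

Suppose that $f\neq0$ is supported in a coset of $\Gamma_j$. Let $f_i$ be its nonzero restrictions to the cosets of $\Gamma_{j+1}$, and put $m=\n f_{\ell^2}^2$, $m_i=\n{f_i}_{\ell^2}^2$. Prescribe $o(v)\not\equiv j\pmod2$. This forces $v\in\Gamma_{j+1}$, so both ends of each $v$-side lie in the same coset. Summing over these $v\neq0$ and applying Cauchy--Schwarz with weights $m_i$, we get
\begin{align*}
Z(f)&\le\sum_v\sum_{\tau\in\Z}\Big(\sum_i\sum_{B(\xi,v)=\tau}f_i(\xi)f_i(\xi+v)\Big)^2\\
&\le\sum_i\frac m{m_i}\sum_v\sum_{\tau\in\Z}\Big(\sum_{B(\xi,v)=\tau}f_i(\xi)f_i(\xi+v)\Big)^2
\le\sum_i\frac m{m_i}\big(Z(f_i)+m_i^2\big).
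\end{align*}
In other words,
\[
\frac{Z(f)}m\le m+\sum_i\frac{Z(f_i)}{m_i}.
\]
Let $J$ be the least integer with $p^J>4N^2$. Every $w\in\Gamma_J\cap A_{2N}$ has $w_1=0$. Hence $Z$ vanishes for functions supported in the intersection of $A_N$ with a coset of $\Gamma_J$. Iterating from $j=0$ to $j=J-1$ gives $Z(f)\le J\n f_{\ell^2}^4$. Since $J\le1+2\log(2N)/\log p$, this proves \eqref{eq:exact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}\textup{(3)}]
Write $\bC_\alpha(N)$ for the constant of the form $k_1^2+\alpha k_2^2$. First let $\alpha=b/p$, where $p$ is prime and $p\nmid b$. Let $\omega=pk_1^2+bk_2^2$, and let $B$ be its bilinear form. By Lemma~\ref{lem:red}, $\bC_\alpha(N)$ is controlled by the sum of $f(Q)$ over $|B(u,v)|<p$, where $\n f_{\ell^2}=1$.

Fix an integer $\tau\ne0$ and $u\ne0$. We count the $v$ with $B(u,v)=\tau$ and $|\omega(v)|\le|\omega(u)|$. By \eqref{eq:gram}, they satisfy $|\det(u,v)|\le2|\tau||\omega(u)|$. Two of them differ by an integer multiple of $(-bu_2,pu_1)/d$, where $d=\gcd(pu_1,bu_2)$ divides $\tau$. The corresponding values of $\det(u,v)$ therefore differ by at least $|\omega(u)|/|\tau|$. So there are at most $5\tau^2$ such $v$.

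By symmetry and \eqref{eq:R}, the parallelograms with $0<|B(u,v)|<p$ contribute $O(p^3)$. Together with \eqref{eq:exact}, this gives
\[
\bC_{b/p}(N)\lesssim p^3+\frac{\log N}{\log p}
\]
with an absolute constant. At $N=\exp(p^4)$ we obtain $\bC_{b/p}(N)<C\log N/\log\log N$, where $C$ is absolute.

For fixed $N$, the function $\alpha\mapsto\bC_\alpha(N)$ is continuous. Hence, for $n\ge3$, the set
\[
O_n=\Big\{\alpha\ne0:\ \bC_\alpha(N)<C\frac{\log N}{\log\log N}\ \text{ for some }N\ge n\Big\}
\]
is open. It contains all $b/p$ with $p\nmid b$ and $p$ large, so it is dense. The required residual set is $\bigcap_nO_n$.
\end{proof}

\section{Global well-posedness for the cubic NLS}\label{sec:gwp}
The last assertion of Theorem~\ref{thm:gwp} follows from Lemma~\ref{lem:ae}, and from the fact that \eqref{eq:D} holds whenever $\inf_{k\ne0}|\omega(k)|>0$. For the rest we follow \cite[Section 4]{HK24}. The only change is that the iteration is run on selected ranges of frequencies. Constants may now depend on $s$ and $\omega$.

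By \eqref{eq:D}, there are $A<\infty$ and $N_j\to\infty$ with $N_j\ge3$ and $\Xi_\omega(N_j)\le A$. Call $N$ \emph{good} if $N_j\le N\le N_j^2$ for some $j$. Then $\Xi_\omega(N)\le2A$. For good $N$ and all $M\ge N$,
\[
\Lambda_\omega\Big(M,\frac1{\log N}\Big)\le\max_{0<|k|\le M}\big(|\omega(k)|\log N\big)^{-1/2}\lesssim\frac{\log M}{\log N}.
\]
Let $I$ be an interval of length at most $1/\log N$, and let $q$ be a square of side at most $2M$. Theorem~\ref{thm:main} and (Y3) give
\begin{equation}\label{eq:Y4}
\n{P_q\psi}_{L^4(I\times\T^2)}\lesssim\Big(\frac{\log M}{\log N}\Big)^{1/4}\n{P_q\psi}_{Y^0(I)} .
\end{equation}
Let $w_N$ be the Fourier multiplier with symbol $1+(|k|/N)^s$, and set $\n\psi_{Z_N}=\n{w_N\psi}_{Y^0(I)}$.

\begin{lemma}[Trilinear estimate]\label{lem:tri}
Uniformly for good $N$, $|I|\le1/\log N$ and $t_0\in I$,
\[
\Big\Vert\int_{t_0}^tS(t-t')(\psi_1\overline{\psi_2}\psi_3)(t')\,dt'\Big\Vert_{Z_N}\lesssim\prod_{i=1}^3\n{\psi_i}_{Z_N}.
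\]
\end{lemma}
\begin{proof}
By density we may assume that the $\psi_i$ have bounded frequency support. By (Y2), it suffices to bound $\int\psi_1\overline{\psi_2}\psi_3\overline{w_N\chi}$ when $\n\chi_{Y^0(I)}\le1$. Decompose each function into pieces of frequency $M\in\{N,2N,4N,\dots\}$, the lowest piece being its image under $P_{\le N}$. Conjugations play no role below, so we may order the frequencies as $M_1\ge M_2\ge M_3$. The frequency $M_0$ of $\chi$ then satisfies $M_0\lesssim M_1$.

Cut $\psi_{1,M_1}$ and $\chi_{M_0}$ into squares of side $M_2$. Each square of one interacts with $O(1)$ squares of the other. By H\"older's inequality, \eqref{eq:Y4}, Cauchy--Schwarz and (Y1), the corresponding term is at most a constant times
\[
\frac{\log M_2}{\log N}\Big(\frac{N^2}{M_2M_3}\Big)^s\Big(\frac{M_0}{M_1}\Big)^s\n{\chi_{M_0}}_{Y^0(I)}\n{\psi_{1,M_1}}_{Z_N}\n{\psi_2}_{Z_N}\n{\psi_3}_{Z_N}.
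\]
Since $\log M_2/\log N\le1+\log(M_2/N)$, the sums over $M_2$ and $M_3$ converge uniformly in $N$. The sum over $M_0\lesssim M_1$ is handled by Schur's test.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gwp}]
By Lemma~\ref{lem:tri}, (Y1) and the contraction principle, there are $\varepsilon_0>0$ and $C_1\ge2$ with the following property. If $N$ is good and $\n{w_N\psi(t_0)}_{L^2}\le2\varepsilon_0$, then a solution exists on $I=[t_0,t_0+1/\log N]$, belongs to $C(I;H^s)\cap Y^s(I)$, and satisfies
\[
\sup_{t\in I}\n{w_N\psi(t)}_{L^2}\le C_1\varepsilon_0 .
\]
It depends in a Lipschitz way on the data. By \eqref{eq:Y4}, $P_{\le M}\psi\to\psi$ in $L^4(I\times\T^2)$. Letting $M\to\infty$ in the identity for $\n{P_{\le M}\psi(t)}_{L^2}^2$ shows that mass is conserved.

Uniqueness in $C(I;H^s)\cap Y^s(I)$ also follows from the contraction argument. Indeed, the $2$-variation of a continuous $V^2$ function tends to zero on shrinking intervals. So any solution in this class lies in the contraction ball for a short time.

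Now let $\n{\psi_0}_{L^2}\le\varepsilon_0$, and put $R=C_1^{1/s}$. Choose $j$ so large that $\n{w_{N_j}\psi_0}_{L^2}\le2\varepsilon_0$. The symbols satisfy $w_{RN}\le1+R^{-s}w_N$. Therefore, at the end of a step with parameter $N$, conservation of mass gives $\n{w_{RN}\psi}_{L^2}\le2\varepsilon_0$. We can thus take successive steps with the good parameters $N=R^iN_j$, where $0\le i\le\log N_j/\log R$. Their total length is at least
\[
\frac{\log N_j}{\log R}\cdot\frac1{2\log N_j}=\frac1{2\log R}.
\]
This time is independent of $\psi_0$. At its end the solution is again in $H^s$ and has the same mass, so the argument can be repeated indefinitely. Negative times are covered by the symmetry $\psi(t)\mapsto\overline{\psi(-t)}$. Any bounded interval is covered by finitely many steps, which can be chosen uniformly for data in a bounded subset of $H^s$. This gives continuous dependence.
\end{proof}

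\begin{thebibliography}{99}

\bibitem{BBCH} J. Bennett, N. Bez, A. Carbery, D. Hundertmark, \emph{Heat-flow monotonicity of Strichartz norms}, Anal. PDE 2 (2009), 147--158.

\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{BD15} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo, Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem{GLY} S. Guo, Z. K. Li, P.-L. Yung, \emph{Improved discrete restriction for the parabola}, Math. Res. Lett. 30 (2023), 1375--1409.

\bibitem{GMO} L. Guth, D. Maldague, C. Oh, \emph{$l^2$ decoupling theorem for surfaces in $\R^3$}, arXiv:2403.18431.

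\bibitem{HK24} S. Herr, B. Kwak, \emph{Strichartz estimates and global well-posedness of the cubic NLS on $\T^2$}, Forum Math. Pi 12 (2024), e14.

\bibitem{HTT} S. Herr, D. Tataru, N. Tzvetkov, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\T^3)$}, Duke Math. J. 159 (2011), 329--349.

\bibitem{K14} N. Kishimoto, \emph{Remark on the periodic mass critical nonlinear Schr\"odinger equation}, Proc. Amer. Math. Soc. 142 (2014), 2649--2660.

\bibitem{LX26} X. Lai, S. Xu, \emph{Sharp endpoint decoupling for the paraboloid in three dimensions}, arXiv:2612.26385.

\bibitem{L06} S. Lee, \emph{Bilinear restriction estimates for surfaces with curvatures of different signs}, Trans. Amer. Math. Soc. 358 (2006), 3511--3533.

\bibitem{LSW} R. Liang, S. Shen, Y. Wang, \emph{Sharp Strichartz estimates on quadratic irrational tori}, arXiv:2609.21069.

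\bibitem{V05} A. Vargas, \emph{Restriction theorems for a surface with negative curvature}, Math. Z. 249 (2005), 97--111.

\bibitem{WX26} M. Wang, Y. Xiong, \emph{Strichartz estimates on two-dimensional irrational tori}, arXiv:2610.09689.

\bibitem{W13} Y. Wang, \emph{Periodic cubic hyperbolic Schr\"odinger equation on $\T^2$}, J. Funct. Anal. 265 (2013), 424--434.

\bibitem{X26} B. Xia, \emph{Sharp $L^4$ Strichartz estimates for Schr\"odinger equations with integral positive-definite binary quadratic forms on $\T^2$}, arXiv:2612.33281.

\end{thebibliography}

\end{document}
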